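\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Matrix discrepancy of all partial sums]{Matrix discrepancy of all partial sums:\\ the rank replaces the dimension}
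\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a dimension-free maximal inequality for matrix discrepancy. Every sequence of Hermitian matrices $A_1,\dots,A_n$ of rank at most $r$ has a signing such that
\[
\Big\|\sum_{i\le k}\eps_iA_i\Big\|\le C\sqrt{\log(2r)}\,\Big\|\sum_{i\le k}A_i^2\Big\|^{1/2}\qquad\text{for all }k\le n .
\]
The order of the matrices is prescribed, $C$ is an absolute constant, and the dependence on $r$ is optimal. The theorem extends the Kadison--Singer theorem, in the form due to Kyng, Luh and Song, to all ranks and all partial sums at once. We also treat general independent random variables. There the standard deviation alone controls the discrepancy in rank one, but not in rank two. The proof applies the shift lemma from the solution of the Koml\'os conjecture to a matrix Brownian motion that is kept positive definite by rare Poisson jumps.
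\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem setup}
Let $A_1,\dots,A_n\in\C^{d\times d}$ be Hermitian, and let $\xi_1,\dots,\xi_n$ be independent real random variables with finite supports $\cS_1,\dots,\cS_n$. The \emph{matrix discrepancy} of these data and its \emph{maximal} version are
\[
\Disc=\min_{\eps_i\in\cS_i}\Big\|\sum_{i=1}^n(\eps_i-\E\xi_i)A_i\Big\|,\qquad
\Disc^*=\min_{\eps_i\in\cS_i}\ \max_{k\le n}\Big\|\sum_{i\le k}(\eps_i-\E\xi_i)A_i\Big\| ,
\]
where $\|\cdot\|$ is the operator norm. In $\Disc^*$ one choice of outcomes has to serve every initial segment. The natural scale for both quantities is
\[
\sigma=\Big\|\sum_{i=1}^n\Var[\xi_i]A_i^2\Big\|^{1/2}.
\]
For Rademacher variables, a random choice gives $\Disc^*=O(\sigma\sqrt{\log(2d)})$, by \cite{Oli,Tro} and L\'evy's inequality. For matrices of rank one and the full sum, the dimension can be removed.

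\begin{theorem}[{\cite[Theorem 1.3]{XXZ}}]\label{th:old}
If every $A_i$ has rank one, then $\Disc\le3\sigma$.
\end{theorem}

Kyng, Luh and Song \cite{KLS} first proved this with the constant $4$, strengthening the solution of the Kadison--Singer problem by Marcus, Spielman and Srivastava \cite{MSS}. The theorem raises two questions. What takes the place of the constant in rank $r$? Does a dimension-free bound hold for $\Disc^*$? We answer them together.

\subsection{Our contribution}

\subsubsection{A maximal inequality in every rank}
Our main result concerns signs.

\begin{theorem}\label{th:main}
There is an absolute constant $C$ with the following property. For all Hermitian $A_1,\dots,A_n\in\C^{d\times d}$ of rank at most $r$ there are $\eps_1,\dots,\eps_n\in\{-1,1\}$ such that
\[
\Big\|\sum_{i\le k}\eps_iA_i\Big\|\le C\sqrt{\log(2r)}\,\Big\|\sum_{i\le k}A_i^2\Big\|^{1/2}\qquad\text{for every }k\le n .
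\]
In particular, $\Disc^*\le C\sigma\sqrt{\log(2r)}$ for Rademacher variables.
\end{theorem}

Thus the rank replaces the dimension in the bound for random signs, and no factor depending on $n$ is paid for the maximum. The factor $\sqrt{\log(2r)}$ is needed even for the last sum: the diagonal matrices of \cite[Proposition 1.7]{XXZ} have $r=2^n$, $\sigma=\sqrt n$ and $\Disc\ge n$. Xie, Xu and Zhu proposed the factor $\max\{\log(r/n),1\}^{1/2}$ for $\Disc$ \cite[Conjecture 1.9]{XXZ}. That form cannot hold, since one may append zero matrices; see also the counterexample in \cite{AS1}. Theorem~\ref{th:main} gives the correct factor for signs, and gives it for all partial sums.

As an illustration, take $A_{uv}=e_ue_v^*+e_ve_u^*$ for the edges $uv$ of a graph. The squares of these matrices add up to the degree matrix.

\begin{corollary}
Order the edges of a graph arbitrarily, and let $\Delta_k$ be the maximum degree of the graph formed by the first $k$ edges. The edges can be signed so that, for every $k$, the signed adjacency matrix of this graph has norm $O(\sqrt{\Delta_k})$.
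\end{corollary}

\subsubsection{General random variables}
Put $R=\max_i\max_{s\in\cS_i}|s-\E\xi_i|\,\|A_i\|$.

\begin{theorem}\label{th:general}
There is an absolute constant $C'$ such that, if every $A_i$ has rank at most $r$, then
\[
\Disc^*\le C'\big(\sigma\sqrt{\log(2r)}+R\log(2r)\big).
\]
If $r=1$, then $\Disc^*\le C'\sigma$.
\end{theorem}

The last assertion is the maximal form of Theorem~\ref{th:old}. For Bernoulli variables it gives a version of the Lyapunov-type theorem of Akemann and Weaver \cite{AW} that is uniform along the sequence.

\begin{corollary}
Suppose that $\|\sum_iu_iu_i^*\|\le1$ and $|u_i|^2\le\epsilon$ for all $i$. For any $t_1,\dots,t_n\in[0,1]$ there is a set $S\subset\{1,\dots,n\}$ with
\[
\max_{k\le n}\Big\|\sum_{i\in S,\ i\le k}u_iu_i^*-\sum_{i\le k}t_iu_iu_i^*\Big\|\le C'\sqrt\epsilon .
\]
\end{corollary}

\subsubsection{A lower bound in rank two}
For general random variables, rank one is the only case in which $\sigma$ suffices.

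\begin{prop}
For every integer $T\ge2$ there are positive semidefinite matrices of rank two and Bernoulli variables with $\sigma\le1$ and $\Disc\ge T-1/T$.
\end{prop}

\begin{proof}
Let $n=T^4$, let $\PP(\xi_i=1)=T^{-2}$, and put $A_i=Te_ie_i^*+T^{-1}e_0e_0^*$ on $\C^{n+1}$. Every entry of the diagonal matrix $\sum_i\Var[\xi_i]A_i^2$ is at most $1$. If some $\eps_i$ equals $1$, the error in coordinate $i$ is $T-1/T$. If none does, the error in coordinate $0$ is $T$.
\end{proof}

\begin{remark}
Our constants are very large, and the proof does not give an efficient algorithm. Theorem~\ref{th:main} does not contain the Matrix Spencer theorem, where $r$ may be as large as $n$. We do not know whether $\log(2r)$ can be replaced by $\log(2+\sigma^{-2}\max_i\Tr A_i^2)$ in the bound for $\Disc^*$.
\end{remark}

\subsection{Related work}
In this subsection the $\xi_i$ are Rademacher variables.

\subsubsection{The full sum in higher rank}
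Cohen \cite{Coh} and Br\"and\'en \cite{Bra} extended \cite{MSS} to positive semidefinite matrices of small trace. Deterministic polynomial-time algorithms were found in \cite{EJ} for rank one and in \cite{JSS} for positive semidefinite matrices of any rank. Kathuria \cite{Kat3} obtained the first bound that is logarithmic in the rank. He proved $\Disc=O(\sqrt{\epsilon\log(2r)})$ when $A_i\succeq0$, $\sum_iA_i=I$ and $\|A_i\|\le\epsilon$. Since $\sigma^2\le\epsilon$ in this situation, his existence theorem follows from the case $k=n$ of Theorem~\ref{th:main}.

The Matrix Spencer conjecture was proved by Akbas and Sra \cite{AS2} and by Kathuria \cite{Kat1}. Akbas and Sra \cite{AS3} then showed that $\Disc=O(\sqrt\nu+\max_i\|A_i\|_F)$, where $\nu\le4\sigma^2$ is an off-diagonal variance that vanishes for diagonal matrices.

\subsubsection{Partial sums}
A bound for the full sum need not extend to partial sums. Guo, Fang and Lu \cite{GFL} proved the Koml\'os conjecture, while Kintali showed that its version for partial sums is false; see \cite{KL,Hol} for both results. The known upper bound in that problem is Banaszczyk's $O(\sqrt{\log n})$ \cite{Ban}.

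For matrices, the closest result to ours is the bound $\Disc^*=O(\sqrt\nu+\max_i\|A_i\|_F\log n)$ of \cite{AS3}. In terms of $\sigma$ and $r$ it reads $O(\sigma\sqrt r\log n)$. Theorem~\ref{th:main} removes the factor $\log n$ and replaces $\sqrt r$ by $\sqrt{\log(2r)}$.

\subsection{Organization}
Section~\ref{sec:prelim} collects the results that we quote. Section~\ref{sec:process} introduces the random process behind the proof. Theorems~\ref{th:main} and~\ref{th:general} are proved in Sections~\ref{sec:main} and~\ref{sec:general}. Section~\ref{sec:ext} extends the main theorem to arbitrary intervals of indices and to infinite series.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and lemmas}
We write $|v|$ for the Euclidean norm and $\preceq$ for the semidefinite order. For a random vector $F$ we put $\|F\|_a=(\E|F|^a)^{1/a}$. The total variation distance between laws is $\TV$.

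Let $B$ be a real Brownian motion on $[0,n]$ with respect to a filtration $(\cF_t)$. Let $\cH_j$ be the sum of the $\C^d$-valued Wiener chaoses of $B$ of orders $0,\dots,j$, and let $\cH_{-1}=\{0\}$. The following facts are standard \cite[Chapter 1]{Nua}.

\begin{lemma}\label{le:chaos}
Let $F\in\cH_j$.
\begin{enumerate}
\item[(i)] The martingale $F_t=\E[F\mid\cF_t]$ lies in $\cH_j$ and equals $\E F+\int_0^t\dot F_s\,dB_s$. Here $\dot F_s\in\cH_{j-1}$ is $\cF_s$-measurable, and $\int_0^n\|\dot F_s\|_2^2\,ds=\|F\|_2^2-|\E F|^2$.
\item[(ii)] $\|F\|_a\le(a-1)^{j/2}\|F\|_2$ for $a\ge2$.
\item[(iii)] If $X=\int A(s)\,dB_s$ for a bounded deterministic Hermitian function $A$, then $XF\in\cH_{j+1}$ and $\|XF\|_2\le2\sqrt{j+1}\,\|\int A(s)^2ds\|^{1/2}\|F\|_2$.
\end{enumerate}
\end{lemma}

To see (iii), write $XF=\delta(A(\cdot)F)+\int A(s)\mathsf D_sF\,ds$, where $\delta$ is the Skorokhod integral and $\mathsf D$ is the Malliavin derivative. The squared $L^2$ norms of the two terms are at most $j+1$ and $j$ times $\|\int A^2\|\,\|F\|_2^2$.

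\begin{lemma}\label{le:girsanov}
Let $\PP$ and $\PP'$ be two laws of a path $(B,Z)$ on $[0,n]$. Under both, $B$ is a Brownian motion and $Z=(Z_a)$ is a finite family of counting processes without common jumps. Suppose that, up to a stopping time $\tau\le n$, their intensities are $\kappa_a$ under $\PP$ and $\kappa_ae^{x_a}$ under $\PP'$, where $\kappa_a$ and $x_a$ are bounded predictable functionals of the path. Then
\[
\TV(\PP,\PP')\le\PP(\tau<n)+\Big(\frac14\,\E\int_0^\tau\sum_a\kappa_ax_a^2e^{|x_a|}\,dt\Big)^{1/2},
\]
where the expectation is taken under $\PP$.
\end{lemma}

\begin{proof}
By Girsanov's theorem for counting processes \cite[Chapter III]{JS}, the relative entropy of $\PP$ with respect to $\PP'$ on $\cF_\tau$ is $\E\int_0^\tau\sum_a\kappa_a(e^{x_a}-1-x_a)\,dt$. Use $e^x-1-x\le\frac12x^2e^{|x|}$ and Pinsker's inequality. Finally, the intersection of any event with $\{\tau=n\}$ belongs to $\cF_\tau$.
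\end{proof}

\subsection{The shift lemma}
Signs will be produced by the following result. It is the form given by Karingula and Lovett to the balancing theorem of Guo, Fang and Lu \cite{GFL}, which in turn builds on Smirnov and Vershynin \cite{SV}.

\begin{lemma}[{\cite[Lemma 1.4]{KL}}]\label{le:KL}
Let $W$ be a random vector in $\R^N$ with finite support, and let $w_1,\dots,w_n\in\R^N$ satisfy $\TV(W,W+w_i)\le1/3$. Then there are signs $\eps_i$ such that $\E W+\frac16\sum_i\eps_iw_i$ lies in the convex hull of the support of $W$.
\end{lemma}

\begin{corollary}\label{co:KL}
Let $W$ be an integrable random vector with values in a closed convex set $\cK\subset\R^N$. Let $w_1,\dots,w_n$ be rational vectors with $\TV(W,W+w_i)<1/6$. Then there are signs $\eps_i$ such that both points $\E W\pm\frac16\sum_i\eps_iw_i$ lie in $\cK$.
\end{corollary}

\begin{proof}
Round the coordinates of $W$ down to a fine grid that contains all the $w_i$. This does not increase the distances $\TV(W,W+w_i)$. Then condition on a box so large that these distances stay below $1/6$ and the mean hardly moves. Apply Lemma~\ref{le:KL} to a pair of independent copies of the resulting vector, with the shifts $(w_i,-w_i)$. We obtain signs for which both points are as close to $\cK$ as we wish. There are finitely many sign patterns, so one of them works exactly.
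\end{proof}

\section{A repaired matrix Brownian motion}\label{sec:process}

\subsection{Outline of the method}
Akbas and Sra \cite{AS3} apply the balancing theorem of \cite{GFL} to a Gaussian density tilted by a determinant of the full sum. To control $n$ partial sums, we construct the distribution one step at a time.

Corollary~\ref{co:KL} has two useful features. It needs only a one-sided constraint, and coordinates that are not shifted enter only through their means. We therefore let the coefficients of the $A_i$ be exactly Gaussian. We keep the partial sums above $-I$ by adding a small positive drift and, at random times, a projection. We call these jumps \emph{repairs}. The numbers of repairs are the extra coordinates.

The repairs are triggered by a resolvent, as in the barrier method of \cite{BSS}, and the resolvent is controlled in expectation, as in \cite{CMP}. The main difficulty is to show that the repairs reveal almost nothing about a shift of one Gaussian coefficient, although this shift moves $r$ directions at once.

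\subsection{Construction and basic estimates}
Fix the parameters
\[
L=10^9,\quad m=\lceil\log_2(2r)\rceil,\quad p=Lm,\quad q=4p,\quad\theta=14q,\quad\sigma_0^2=\frac1{L^3m},\quad\eta=2^{-p/2}r^{1/8}.
\]
Since $r\le2^m$, they satisfy
\begin{equation}\label{eq:param}
2^p\ge128q^2r,\qquad\eta\le L^{-m},\qquad2\sqrt{m+1}\,\sigma_0+\theta\sigma_0^2\le\frac1L,\qquad p^2\sigma_0^2=\frac mL .
\end{equation}
Until the end of Section~\ref{sec:main}, unless stated otherwise, we assume that $\|\sum_iA_i^2\|\le\sigma_0^2$. For $t\in(k-1,k]$ put $A(t)=A_k$, and let
\[
X_t=\int_0^tA(s)\,dB_s,\qquad V_t=\int_0^tA(s)^2\,ds .
\]

Write $A_k=\sum_la_lv_lv_l^*$ with orthonormal $v_l$ and $|a_1|\ge|a_2|\ge\cdots$. For $j\le\operatorname{rank}A_k$ put
\[
P_{kj}=\sum_{l\le j}v_lv_l^*,\qquad b_{kj}=a_j^2-a_{j+1}^2\ge0,\qquad\text{so that}\qquad A_k^2=\sum_jb_{kj}P_{kj}.
\]
Here $a_l=0$ for $l>\operatorname{rank}A_k$. Our process is
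\[
M_t=I+X_t+\theta V_t+D_t,\qquad D_t=\sum_{k,j}Z_{kj}(t)P_{kj},\qquad G_t=M_t^{-1}.
\]
The counting process $Z_{kj}$ starts at $0$ and can jump only during $(k-1,k]$. With $P=P_{kj}$ and $b_P=b_{kj}$, its intensity there is
\begin{equation}\label{eq:rate}
\kappa_P=b_P\Big(\frac{1+T_P}4\Big)^p,\qquad T_P=\|PG_{t-}P\| .
\end{equation}
We usually omit the time variable. The symbol $\sum_P$ denotes the sum over the projections of the current step, so that $\sum_Pb_PP=A^2$.

Let $\tau_\Lambda$ be the first time at which $\Tr G_t$ reaches a level $\Lambda>d$. Up to $\tau_\Lambda$ the intensities are bounded, and the process is obtained by thinning Poisson processes independent of $B$. Let $(\cF_t)$ be the joint filtration. A repair can only decrease $G$, because
\begin{equation}\label{eq:wood}
(M+P)^{-1}=G-GP(I+PGP)^{-1}PG\preceq G-\frac{GPG}{1+T_P}.
\end{equation}

The first lemma shows that the drift and the repairs outweigh the It\^o correction of $G$.

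\begin{lemma}\label{le:dom}
Whenever $M\succ0$,
\[
q\,AGA\preceq\theta A^2+\frac1q\sum_P\frac{\kappa_P}{1+T_P}\,P .
\]
\end{lemma}

\begin{proof}
Drop the index $k$. The numbers $T_j=\|P_jGP_j\|$ increase with $j$. Let $j_0$ be the last index with $T_j\le7$; if there is none, let $j_0=0$ and $P_0=0$. Put $A'=AP_{j_0}$ and $A''=A-A'$. Then $A'GA'\preceq7A^2$. For every vector $v$, the Cauchy--Schwarz inequality and $a_l^2=\sum_{j\ge l}b_j$ give
\[
|G^{1/2}A''v|^2\le r\sum_{l>j_0}a_l^2T_l|\ip{v_l}{v}|^2\le r\sum_{j>j_0}b_jT_j|P_jv|^2 .
\]
Hence $AGA\preceq14A^2+2r\sum_{j>j_0}b_jT_jP_j$. For $T>7$ we have, by \eqref{eq:param},
\[
\Big(\frac{1+T}4\Big)^p\ge2^{p-6}(1+T)^2\ge2q^2r\,T(1+T),
\]
and the lemma follows.
\end{proof}

\begin{lemma}\label{le:super}
Almost surely the process is defined, with $M_t\succ0$, on all of $[0,n]$. If $K$ is a fixed matrix with at most $r$ orthonormal columns, then
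\begin{equation}\label{eq:tail}
\PP\Big(\sup_t\|K^*G_tK\|\ge2\Big)\le r2^{-q}.
\end{equation}
At every fixed time,
\begin{equation}\label{eq:rare}
\|\kappa_P\|_4\le\eta^2b_P .
\end{equation}
\end{lemma}

\begin{proof}
Let $K$ be any fixed matrix, let $S=K^*GK$, and let $1\le j\le q$ be an integer. We show that $\Tr S^j$, stopped at $\tau_\Lambda$, is a supermartingale. Between repairs,
\[
dG=-GAG\,dB+(GAGAG-\theta GA^2G)\,dt .
\]
With $H=K^*GAGK$, the second-order term in It\^o's formula for $\Tr S^j$ is
\[
\frac j2\sum_{a+b=j-2}\Tr(S^aHS^bH).
\]
Put $\Sigma=G^{1/2}KK^*G^{1/2}$ and $\tilde A=G^{1/2}AG^{1/2}$. Young's inequality in an eigenbasis of $\Sigma$ gives
\[
\Tr(S^aHS^bH)=\Tr(\Sigma^{a+1}\tilde A\Sigma^{b+1}\tilde A)\le\Tr(\Sigma^j\tilde A^2)=\Tr(S^{j-1}K^*GAGAGK).
\]
A repair replaces $S$ by some $S'$ with $0\preceq S'\preceq S$. Jensen's inequality in an eigenbasis of $S'$ gives $\Tr S'^j\le\Tr(S^{j-1}S')$. Together with \eqref{eq:wood}, this shows that the drift of $\Tr S^j$, including the compensator of the jumps, is at most
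\begin{equation}\label{eq:drift}
\Tr\Big(S^{j-1}K^*G\Big[\frac{j(j+1)}2AGA-j\theta A^2-\sum_P\frac{\kappa_P}{1+T_P}P\Big]GK\Big).
\end{equation}
The bracket is negative semidefinite by Lemma~\ref{le:dom}.

For $K=I$ and $j=1$ we get $\PP(\tau_\Lambda\le n)\le d/\Lambda$, which proves the first assertion. For $K$ as in the statement and $j=q$, we obtain a nonnegative supermartingale on $[0,n]$ that starts at most at $r$. This gives \eqref{eq:tail}, and also $\E T_P^q\le r$. Therefore
\[
\E\Big(\frac{1+T_P}4\Big)^{q}\le2^{-q}\,\frac{1+\E T_P^q}2\le2^{-q}r=\eta^8,
\]
which is \eqref{eq:rare}.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

Put $Y_k=B_k-B_{k-1}$ and $W=\big((Y_k)_k,(Z_{kj}(n))_{k,j}\big)$. Let $\mathbf e_i$ be the unit vector in the direction of the coordinate $Y_i$. The main theorem is a consequence of the following estimate, which we prove afterwards.

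\begin{theorem}\label{th:shift}
For every $i$ we have $\TV(W,W+\frac14\mathbf e_i)\le0.15$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:main}]
Suppose first that $\|V_n\|\le\sigma_0^2$. By Lemma~\ref{le:super}, $W$ takes its values in the closed convex set
\[
\cK=\Big\{(y,z):\ I+\sum_{i\le k}\Big(y_iA_i+\theta A_i^2+\sum_jz_{ij}P_{ij}\Big)\succeq0\ \text{ for all }k\le n\Big\}.
\]
We have $\E Y_i=0$, and $\sum_j\E Z_{ij}(n)P_{ij}\preceq\eta^2A_i^2$ by \eqref{eq:rare}. Theorem~\ref{th:shift} and Corollary~\ref{co:KL} give signs with
\[
I+(\theta+\eta^2)V_k\pm\frac1{24}\sum_{i\le k}\eps_iA_i\succeq0\qquad\text{for all }k .
\]
All partial sums therefore have norm at most $48$. By scaling, every sequence of Hermitian matrices of rank at most $r$ has signs with
\begin{equation}\label{eq:uniform}
\max_k\Big\|\sum_{i\le k}\eps_iA_i\Big\|\le C_1\Big\|\sum_iA_i^2\Big\|^{1/2},\qquad C_1=48L^{3/2}\sqrt m .
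\end{equation}

Now let the sequence be arbitrary, and put $\sigma_k=\|\sum_{i\le k}A_i^2\|^{1/2}$. These numbers increase with $k$, so the sets $I_j=\{k:2^{j-1}<\sigma_k\le2^j\}$ are intervals. Apply \eqref{eq:uniform} to each of them separately. For $k\in I_j$, the $k$th partial sum has norm at most $C_1\sum_{l\le j}2^l\le4C_1\sigma_k$. Since $m\le3\log(2r)$, the theorem follows.
\end{proof}

\subsection{The effect of a shift}
For a unit vector $u\in\C^d$ define
\[
\delta_P(u)=\frac{|PGu|^2}{1+T_P}.
\]
By \eqref{eq:wood}, a repair lowers $\ip u{Gu}$ by at least $\delta_P(u)$. The next lemma is the key estimate. It says that the repairs are exponentially unlikely to have a noticeable effect on a given direction. Its proof occupies Section~\ref{sub:key}.

\begin{lemma}\label{le:key}
For every fixed unit vector $u$,
\[
\E\int_0^n\sum_P\kappa_P\,\delta_P(u)^2\,dt\le20^{2m+7}L^{-m}.
\]
\end{lemma}

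\begin{proof}[Proof of Theorem \ref{th:shift}]
Let $\PP$ be the law of the path $(B,Z)$. Put $h=1/4$ and $\iota(t)=\int_0^t\mathbf 1_{(i-1,i]}$. The measure $\mathbb Q=e^{hY_i-h^2/2}\,\PP$ satisfies $\TV(\PP,\mathbb Q)\le h/2$. Let $\PP'$ be the law of $(B-h\iota,Z)$ under $\mathbb Q$. Under $\PP'$ the first component is again a Brownian motion, but the intensities \eqref{eq:rate} are computed from
\[
M'_t=M_t+h\iota(t)A_i
\]
instead of $M_t$. The law of $W+h\mathbf e_i$ under $\PP'$ is the law of $W$ under $\mathbb Q$. Hence
\begin{equation}\label{eq:split}
\TV(W,W+h\mathbf e_i)\le\tfrac18+\TV(\PP,\PP').
\end{equation}

Let the columns $u_l$ of $K$ form an orthonormal basis of the range of $A_i$, and put $S=K^*GK$. Let $\tau$ be the minimum of $n$, $\tau_\Lambda$ and the first time at which $\|S\|$ reaches $2$. By Lemma~\ref{le:super} and its proof, $\PP(\tau<n)\le r2^{-q}+d/\Lambda$.

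Write $M'=M+KaK^*$, where $\|a\|\le\sigma_0/4$. Up to time $\tau$ we have $\|a\|\,\|S\|\le1/2$. Thus $M'\succ0$, and
\[
G-(M')^{-1}=GK(I+aS)^{-1}aK^*G,\qquad\|(I+aS)^{-1}a\|\le\sigma_0/2 .
\]
Let $T'_P$ be the analogue of $T_P$ for $M'$. The quantity $\|K^*GP\|^2$ is at most $\|S\|T_P$, and also at most $\sum_l|PGu_l|^2$. It follows that
\[
\frac{|T'_P-T_P|}{1+T_P}\le\frac{\sigma_0}2\,\frac{\|K^*GP\|^2}{1+T_P}\le\frac{\sigma_0}2\min\Big\{2,\sum_l\delta_P(u_l)\Big\}.
\]
The logarithm of the ratio of the two intensities is $x_P=p\log\frac{1+T_P'}{1+T_P}$. By the last display and \eqref{eq:param},
\[
|x_P|\le2p\sigma_0\le m,\qquad x_P^2\le\frac{mr}L\sum_l\delta_P(u_l)^2 .
\]
Lemma~\ref{le:key} and $r\le2^m$ now give
\[
\E\int_0^\tau\sum_P\kappa_Px_P^2e^{|x_P|}\,dt\le\frac{me^mr^2}L\,20^{2m+7}L^{-m}\le\frac{20^7}L\Big(\frac{10^4}L\Big)^m\le10^{-4}.
\]
Apply Lemma~\ref{le:girsanov} and let $\Lambda\to\infty$. We get $\TV(\PP,\PP')\le r2^{-q}+0.005\le0.01$, and \eqref{eq:split} completes the proof.
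\end{proof}

\begin{remark}
Lemma~\ref{le:key} is not needed in rank one. Indeed, \eqref{eq:drift} with $j=1$ gives $\E\int\sum_P\kappa_P\delta_P(u)\,dt\le2$, and $\delta_P(u_l)\le2$ up to time $\tau$. This is enough when $r=1$. In higher rank it would lose a power of $r$.
\end{remark}

\subsection{Repairs are rarely felt in a given direction}\label{sub:key}
Each repair is rare, by \eqref{eq:rare}. The difficulty is that $|PGu|$ could be large exactly when the repair $P$ is likely. To exclude this we approximate $Gu$ by a Gaussian polynomial, for which hypercontractivity limits such correlations. The first lemma supplies the polynomials.

\begin{lemma}\label{le:galerkin}
Let $u$ be a unit vector. The interval $[0,n]$ can be divided into at most $L^m$ intervals with the following property. For each of them, say $[s,t]$, there is an $\cF_s$-measurable $F\in\cH_m$ with
\[
\|F\|_2\le2,\qquad\|u-(I+X_s+\theta V_s)F\|_2\le L^{-m},\qquad\theta\,\E\ip F{(V_t-V_s)F}\le2L^{-m}.
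\]
\end{lemma}

\begin{proof}
Let $N_t$ be multiplication by $X_t+\theta V_t$. By Lemma~\ref{le:chaos}(iii) and \eqref{eq:param}, it maps $\cH_m$ to $\cH_{m+1}$ with norm at most $1/L$, and it is norm continuous in $t$. Let $\Pi$ be the orthogonal projection onto $\cH_m$. The operator $\mathsf G_t=(I+\Pi N_t)^{-1}$ on $\cH_m$ is positive and has norm at most $2$. Put
\[
\Phi_t=\mathsf G_tu=\sum_{j\ge0}(-\Pi N_t)^ju,\qquad c(t)=\E\ip u{\Phi_t}.
\]
Then $\Phi_t$ is $\cF_t$-measurable, and $\|\Phi_t\|_2\le2$. In the expansion of
\[
u-(I+N_t)\Phi_t=-(I-\Pi)N_t\Phi_t
\]
the terms with $j<m$ vanish, since $N_t$ raises the order by at most one. The norm of this vector is therefore at most $2L^{-m-1}\le L^{-m}$.

Let $s<t$, and put $e=\E\ip{\Phi_s}{(V_t-V_s)\Phi_s}$ and $J=\Pi(N_t-N_s)$. The increment $X_t-X_s$ is centered and independent of $\Phi_s$. Hence
\[
\E\ip{\Phi_s}{J\Phi_s}=\theta e,\qquad\|J\Phi_s\|_2^2\le(1+\theta^2\sigma_0^2)e .
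\]
The identity $\mathsf G_s-\mathsf G_t=\mathsf G_sJ\mathsf G_s-\mathsf G_sJ\mathsf G_tJ\mathsf G_s$ gives
\[
c(s)-c(t)\ge\theta e-2(1+\theta^2\sigma_0^2)e\ge\theta e/2 .
\]
So $c$ is continuous, positive and nonincreasing, with $c(0)=1$. Divide $[0,n]$ into at most $L^m$ intervals on each of which $c$ drops by at most $L^{-m}$, and take $F=\Phi_s$ on $[s,t]$.
\end{proof}

The second lemma controls the error of the approximation. We use the notation of Lemma~\ref{le:chaos}(i).

\begin{lemma}\label{le:bellman}
Let $U,F\in\cH_j$, and let $(H_t)$ be an adapted $\C^d$-valued process with $\int_0^n\|H_t\|_4^2\,dt<\infty$. Define
\[
\rho_t=U_t-D_tF_t-\theta\int_0^tA(s)^2H_s\,ds,\qquad\psi_t=G_t\rho_t,\qquad\cE_t=\ip{\rho_t}{G_t\rho_t},
\]
\[
y_P=\frac{|P\psi_t|^2}{1+T_P},\qquad z_P=|PF_t|^2,\qquad
\Gamma=20^{j+1}\big(\|U\|_2^2+\eta\|F\|_2^2\big)+4\theta\int_0^n\|A(t)H_t\|_4^2\,dt .
\]
Then
\[
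\sup_t\|\cE_t\|_2\le\Gamma\qquad\text{and}\qquad\E\int_0^n\sum_P\kappa_P(y_P+z_P)^2\,dt\le5\Gamma^2 .
\]
\end{lemma}

\begin{proof}
We bound the drift of $\cE^2$ and then use induction on $j$.

\emph{Between repairs.} Here $d\rho=\alpha\,dB-\theta A^2H\,dt$ with $\alpha_t=\dot U_t-D_t\dot F_t$, and $dM=A\,dB+\theta A^2dt$. It\^o's formula gives
\[
d\cE=\operatorname{Re}\ip\psi{2\alpha-A\psi}\,dB+\Big(-\theta|A\psi|^2-2\theta\operatorname{Re}\ip{AH}{A\psi}+|G^{1/2}(\alpha-A\psi)|^2\Big)dt .
\]
Put $a=|G^{1/2}\alpha|^2$ and $g=|G^{1/2}A\psi|^2$. Since $|G^{-1/2}\psi|^2=\cE$, the square of the coefficient of $dB$ is at most $\cE(8a+2g)$. The continuous part of the drift of $\cE^2$ is therefore at most
\begin{equation}\label{eq:cont}
\cE\big(-\theta|A\psi|^2+4\theta|AH|^2+12a+6g\big).
\end{equation}

\emph{At a repair.} The pair $(\rho,M)$ becomes $(\rho-PF_t,M+P)$. With $\phi=\psi+F_t$ we have $\rho-PF_t=M\phi-(M+P)F_t$. By \eqref{eq:wood}, the new value of $\cE$ is
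\[
\cE^+=\cE+z_P-\ip{P\phi}{(I+PGP)^{-1}P\phi}\le\cE-\tfrac12y_P+2z_P .
\]
In the last step we used $|P\phi|^2\ge\frac12|P\psi|^2-z_P$. Moreover $y_P\le\cE$, because $|P\psi|^2\le T_P\cE$. Since $\cE^+\ge0$, it follows that
\begin{equation}\label{eq:jump}
(\cE^+)^2-\cE^2\le-\tfrac34\cE y_P+4\cE z_P+4z_P^2 .
\end{equation}

\emph{Integration.} Lemma~\ref{le:dom} gives $6g\le\frac14(\theta|A\psi|^2+\sum_P\kappa_Py_P)$. By \eqref{eq:cont} and \eqref{eq:jump}, the total drift of $\cE^2$ is at most
\[
-\frac12\cE\sum_P\kappa_Py_P+\cE\beta+4\sum_P\kappa_Pz_P^2,\qquad\text{where }\ \beta=12a+4\theta|AH|^2+4\sum_P\kappa_Pz_P .
\]
Put
\[
\beta_*=\int_0^n\|\beta_t\|_2\,dt,\qquad\gamma=\E\int_0^n\sum_P\kappa_Pz_P^2\,dt,\qquad Q=2\cE_0^2+\beta_*^2+8\gamma .
\]
Stop the process at a localizing time before which $\cE$, $G$ and $F_t$ are bounded, and let $\mu$ be the supremum over $t$ of the $L^2$ norm of the stopped value of $\cE_t$. Then $\mu$ is finite. Integrating the drift bound shows that both $\mu^2$ and the stopped version of $\frac12\E\int\cE\sum_P\kappa_Py_P\,dt$ are at most $\cE_0^2+\mu\beta_*+4\gamma$. From $\mu\beta_*\le\frac12(\mu^2+\beta_*^2)$ we get first $\mu^2\le Q$, and then $\cE_0^2+\mu\beta_*+4\gamma\le Q$. We remove the stopping by Fatou's lemma and use $y_P\le\cE$. The result is
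\[
\sup_t\|\cE_t\|_2^2\le Q,\qquad\E\int_0^n\sum_P\kappa_P(y_P+z_P)^2\,dt\le4Q+2\gamma\le5Q .
\]
It remains to prove that $\sqrt Q\le\Gamma$.

\emph{Induction.} H\"older's inequality, \eqref{eq:rare} and Lemma~\ref{le:chaos}(ii) give
\[
\|\kappa_Pz_P\|_2\le\eta^27^jb_P\|PF\|_2^2,\qquad\E\,\kappa_Pz_P^2\le\eta^249^jb_P\|PF\|_2^2\,\|F\|_2^2 .
\]
Also $\int_0^n\sum_Pb_P\|PF\|_2^2\,dt=\E\ip F{V_nF}\le\|F\|_2^2$. Hence
\[
4\int_0^n\Big\|\sum_P\kappa_Pz_P\Big\|_2dt+\sqrt{8\gamma}\le7^{j+1}\eta\|F\|_2^2 .
\]
If $j=0$, then $a=0$. If $j\ge1$, fix $t$ and apply the induction hypothesis to $\dot U_t,\dot F_t\in\cH_{j-1}$ with $H=0$. These two vectors are $\cF_t$-measurable, so the value at time $t$ of the associated process $\rho$ is exactly $\alpha_t$. Thus $\|a_t\|_2\le20^j(\|\dot U_t\|_2^2+\eta\|\dot F_t\|_2^2)$. In both cases Lemma~\ref{le:chaos}(i) yields
\[
\int_0^n\|a_t\|_2\,dt\le20^j\big(\|U\|_2^2-|\E U|^2+\eta\|F\|_2^2\big).
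\]
Finally, $\cE_0=|\E U|^2$ and $\sqrt Q\le\sqrt2\,\cE_0+\beta_*+\sqrt{8\gamma}$. Since $12\cdot20^j+7^{j+1}\le20^{j+1}$, we conclude that $\sqrt Q\le\Gamma$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:key}]
Let $[s,t]$ and $F$ be as in Lemma~\ref{le:galerkin}, and put $e=\E\ip F{(V_t-V_s)F}$. Apply Lemma~\ref{le:bellman} with $j=m+1$, this vector $F$, and
\[
U=u-(I+X_t+\theta V_s)F,\qquad H=F\,\mathbf 1_{(s,t]} .
\]
At every time in $[s,t]$ we then have $\rho=u-MF$, and so $Gu=\psi+F$. Therefore $\delta_P(u)\le2(y_P+z_P)$ on this interval.

The increment $X_t-X_s$ is centered and independent of $\cF_s$, so $\|U\|_2^2\le L^{-2m}+e\le2L^{-m}$. Moreover $\eta\|F\|_2^2\le4L^{-m}$. By Lemma~\ref{le:chaos}(ii), the last term of $\Gamma$ is at most $4\theta3^me\le8\cdot3^mL^{-m}$. Thus $\Gamma\le20^{m+3}L^{-m}$, and
\[
\E\int_s^t\sum_P\kappa_P\,\delta_P(u)^2\le20\,\Gamma^2\le20^{2m+7}L^{-2m}.
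\]
Summing over the at most $L^m$ intervals proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{th:general}}\label{sec:general}

We first round a fractional point by the bit-by-bit method of Lov\'asz, Spencer and Vesztergombi \cite{LSV}, keeping track of the variance as we go.

\begin{lemma}\label{le:round}
Let $H_1,\dots,H_n$ be Hermitian matrices of rank at most $r$ and norm at most $\lambda$, where $\lambda>0$. Let $t\in[0,1]^n$, and put $v=\|\sum_it_iH_i^2\|$ and $K=C\sqrt{\log(4r)}$, with $C$ as in Theorem~\ref{th:main}. Then there is $x\in\{0,1\}^n$ with
\[
\max_k\Big\|\sum_{i\le k}(x_i-t_i)H_i\Big\|\le3K\big(\sqrt v+2K\lambda\big).
\]
\end{lemma}

\begin{proof}
By continuity we may assume that $t\in2^{-N}\mathbb Z^n$. Start from $t^{(N)}=t$. Given $t^{(l)}\in2^{-l}\mathbb Z^n\cap[0,1]^n$ with $l\ge1$, put $v_l=\|\sum_it^{(l)}_iH_i^2\|$. Let $O$ be the set of indices for which $2^lt_i^{(l)}$ is odd.

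The matrices $H_i\oplus\lambda^{-1}H_i^2$, $i\in O$, have rank at most $2r$. The sum of their squares has norm at most $2^lv_l$. Choose signs $\eps_i$ for them by Theorem~\ref{th:main}, and obtain $t^{(l-1)}$ by adding $2^{-l}\eps_i$ to the coordinates in $O$. Then $t^{(l-1)}\in2^{-(l-1)}\mathbb Z^n\cap[0,1]^n$.

The first block shows that each partial sum changes by at most $K2^{-l/2}\sqrt{v_l}$ in norm. The second block shows that $v_{l-1}\le v_l+K\lambda2^{-l/2}\sqrt{v_l}$, and hence $\sqrt{v_{l-1}}\le\sqrt{v_l}+\frac12K\lambda2^{-l/2}$. As $\sum_{l\ge1}2^{-l/2}<3$, every $\sqrt{v_l}$ is at most $\sqrt v+2K\lambda$. Add up the changes and take $x=t^{(0)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:general}]
We may assume that $\sigma>0$. If $\E\xi_i\in\cS_i$, take $\eps_i=\E\xi_i$ and discard the index $i$. Otherwise let $s_i$ and $s_i'$ be the two consecutive points of $\cS_i$ that enclose $\E\xi_i$, with $s_i$ the nearer one. Write
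\[
\E\xi_i=s_i+t_i(s_i'-s_i),\qquad0<t_i\le\tfrac12,\qquad H_i=(s_i'-s_i)A_i .
\]
Since $(\xi_i-s_i)(\xi_i-s_i')\ge0$, we have $\Var[\xi_i]\ge t_i(1-t_i)(s_i'-s_i)^2$. Hence $\|\sum_it_iH_i^2\|\le2\sigma^2$. Also $\|H_i\|\le2R$. For $x_i\in\{0,1\}$ the outcome $\eps_i=s_i+x_i(s_i'-s_i)$ satisfies $(\eps_i-\E\xi_i)A_i=(x_i-t_i)H_i$. The first assertion now follows from Lemma~\ref{le:round} with $\lambda=2R$.

Suppose that $r=1$. Put $x_i=0$ whenever $\|H_i\|>\sigma$. For these indices $\pm H_i\preceq H_i^2/\sigma$, because $H_i$ has rank one. They therefore contribute at most $2\sigma$ to the norm of any partial sum. Apply Lemma~\ref{le:round} with $\lambda=\sigma$ to the remaining indices.
\end{proof}

\section{Intervals and infinite series}\label{sec:ext}

Because the dependence on the rank is so weak, many constraints can be imposed at once by taking direct sums. For instance, every interval of indices can be balanced on its own scale. For an interval $I\subset\{1,\dots,n\}$ put $\sigma_I=\|\sum_{i\in I}A_i^2\|^{1/2}$.

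\begin{corollary}
If $A_1,\dots,A_n$ are Hermitian of rank at most $r$, then there are signs such that, for every interval $I$,
\[
\Big\|\sum_{i\in I}\eps_iA_i\Big\|=O\Big(\sigma_I\sqrt{\log(2r)+\log\log(4n)}\Big).
\]
\end{corollary}

\begin{proof}
For $s\in\{2^j:j\in\mathbb Z\}$, call an index $i$ active at scale $s$ if $s/n<\|A_i\|\le s$. Each index is active at no more than $1+\log_2n$ scales. At each scale, cut the active indices into consecutive blocks, and close a block as soon as its sum of squares exceeds $s^2$ in norm. The sum of squares of every block then has norm at most $2s^2$.

Form a direct sum with one summand for each scale $s$ and each block. Let $\tilde A_i$ equal $A_i/s$ in the summands whose block contains $i$, and zero in the others. These matrices have rank at most $r(1+\log_2n)$, and $\|\sum_i\tilde A_i^2\|\le2$. Choose signs for them by Theorem~\ref{th:main}.

Suppose that $s/2<\sigma_I\le s$. The indices in $I$ that are not active at scale $s$ contribute at most $s$ in total. The interval $I$ contains no closed block, so it meets at most two blocks of this scale. The contribution of each is a difference of two partial sums in the corresponding summand, multiplied by $s$.
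\end{proof}

Bounds for full sums, applied to blocks of an infinite series, give only a convergent subsequence of partial sums. The maximal inequality gives convergence.

\begin{corollary}
Let $A_1,A_2,\dots$ be self-adjoint operators of uniformly bounded rank on a Hilbert space. If $\sum_iA_i^2$ converges in operator norm, then $\sum_i\eps_iA_i$ converges in operator norm for some choice of signs.
\end{corollary}

\begin{proof}
Choose $n_1<n_2<\cdots$ with $\|\sum_{i>n_j}A_i^2\|\le4^{-j}$. The operators with $n_j<i\le n_{j+1}$ act on a common finite-dimensional subspace. By Theorem~\ref{th:main}, they can be signed so that all partial sums within this block have norm $O(2^{-j})$. The resulting series is Cauchy.
\end{proof}

\end{document}
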